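\documentclass{scrartcl}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\providecommand{\keywords}[1]{\textbf{\textit{Keywords: }} #1}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\hur}{\mathcal{H}}
\newcommand{\qbar}{\overline{\qq}}
\begin{document}
\title{On full number fields ramified within a fixed set of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Roberts and Venkatesh conjectured that, for every non-abelian finite simple group $T$, infinitely many number fields with Galois group $A_m$ or $S_m$ are unramified outside the primes dividing $|T|$. Roberts later conjectured that the number of such fields of degree $m$ is unbounded in $m$. We prove both conjectures for every $T$ whose order is divisible by $30$ and by at least one further prime. In particular, they hold for the set $\{2,3,5,7\}$. The fields are fibres of Hurwitz curves built on a tower of modular curves, taken at one fixed elliptic curve.
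\end{abstract}
\keywords{Galois theory; restricted ramification; Hurwitz spaces; modular curves.}

\section{Introduction}
A number field of degree $m$ is called \textit{full} if the Galois group of its normal closure over $\qq$ is $A_m$ or $S_m$. For a finite set $P$ of primes, let $F_P(m)$ be the number of isomorphism classes of full fields of degree $m$ in which all finite primes outside $P$ are unramified. This number is finite by Hermite's theorem.

Full fields are easy to write down; a root of $X^m-X-1$ generates one. The difficulty is to keep $P$ fixed while $m$ grows. Malle and Roberts \cite{MR} asked whether infinitely many full fields can be unramified outside a given $P$. A negative answer was at first expected for all $P$ (\cite[Conjecture 12.2]{Ro98}), in agreement with Bhargava's mass heuristic. The study of Hurwitz spaces reversed this expectation for the following sets.

\begin{defi}[anabelian set]
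Write $\pi(T)$ for the set of prime divisors of the order of a finite group $T$. A finite set $P$ of primes is \textit{anabelian} if $P\supseteq\pi(T)$ for some non-abelian finite simple group $T$.
\end{defi}

\noindent\textbf{Conjecture 1} (Roberts--Venkatesh, \cite[Conjecture 1.1]{RV}): If $P$ is anabelian, then infinitely many full fields are unramified outside $P$.

\smallskip
\noindent\textbf{Conjecture 2} (Roberts, \cite{Ro17}): If $P$ is anabelian, then the sequence $F_P(m)$ is unbounded.

\smallskip
Roberts and Venkatesh construct Hurwitz covers of unbounded degree with alternating or symmetric monodromy and good reduction outside $\pi(T)$. What is missing is a proof that the Galois group survives specialization at $P$-integral points, where Hilbert's irreducibility theorem gives no information. Extensive numerical evidence is collected in \cite{Ro17}, but we know of no published proof of either conjecture for any set $P$. We show:

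\begin{theorem}\label{main}
Let $T$ be a finite simple group whose order is divisible by $30$ and by a prime larger than $5$. Then $F_P(m)$ is unbounded for every finite set $P\supseteq\pi(T)$.
\end{theorem}

This includes all $A_n$ with $n\ge7$, all sporadic groups, and all groups of Lie type of rank at least $3$. We do not settle the conjectures completely. The simple groups not covered by the theorem are:
\begin{itemize}
\item $A_5$, $A_6$ and $PSU_4(2)$, for which $\pi(T)=\{2,3,5\}$;
\item the groups ${}^2B_2(q)$ and ${}^2G_2(q)$;
\item the groups $PSL_2(q)$, $PSL_3(q)$, $PSU_3(q)$, $G_2(q)$ and ${}^3D_4(q)$ with $q\equiv\pm2$ mod $5$.
\end{itemize}

In Section \ref{exist} we construct an infinite family of covers of the $j$-line and specialize all of them at the same point. We prove that the Galois group of the fibre has \textit{bounded index} in the monodromy group, which suffices for large alternating groups. The index bound is an instance of the arithmetic analogue of Nori's theorem due to Bost and Charles \cite{BC}. Our task is to find covers that satisfy its local hypotheses uniformly. In Section \ref{explicit} we choose the specialization points and deduce Theorem \ref{main}. The classification of finite simple groups is used in Lemma \ref{full} and in Section \ref{explicit}.

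\section{Existence results}\label{exist}
Set
$$\kappa:=2^8\cdot3^3\cdot5^{5/2}<386393<73^3.$$
This section is devoted to the following criterion.

\begin{theorem}\label{crit}
Let $a,b,c$ be coprime non-zero integers with $a+b=c$, and let $P$ be the set of primes dividing $30abc$. Let $\ell\ge7$ be a prime dividing $abc$ such that $\ell\nmid v_\ell(abc)$. Let $a_0$ be the product of the $p^{v_p(a)}$ over all primes $p\ge7$ with $\ell\nmid v_p(a)$. If
$$a_0^4>\kappa\cdot\max(|a|,|b|,|c|),$$
then $F_P(m)$ is unbounded.
\end{theorem}

For a place $v$ of $\qq$, we write $\cc_v$ for the completed algebraic closure of $\qq_v$, with $|p|_p=1/p$. Discs are open unless stated otherwise.

\subsection{A degree bound}
The first lemma is a form of the degree bounds in \cite{BC} and \cite{CDT}. We give the short proof by the box principle of Perelli and Zannier \cite{PZ}, following \cite[Appendix B]{CDT}.

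\begin{lemma}\label{box}
Let $j_0\in\qq$. For each place $v$, let $\varphi_v$ be an analytic map from the unit disc of $\cc_v$ to $\pp^1$ with $\varphi_v(0)=j_0$. Assume that $\varphi_v(s)=j_0+s$ for almost all $v$, and that
$$R:=\prod_v|\varphi_v'(0)|_v>1.$$
Then there is a constant $d_0$ with the following property. Let $Y\to\pp^1$ be a finite map from a smooth connected projective curve over $\qq$, and let $y\in Y(\qq)$ be an unramified point over $j_0$. If every $\varphi_v$ lifts to an analytic map into $Y$ with $0\mapsto y$, then $\deg(Y\to\pp^1)\le d_0$.
\end{lemma}
\begin{proof}
Put $t=j-j_0$. Let $S$ consist of $\infty$ and the places with $\varphi_v(s)\ne j_0+s$. Shrink the discs at $v\in S$ slightly, keeping $R>1$, so that $\varphi_v$ and its lifts are defined on the closed unit disc. For $v\in S$ write $t\circ\varphi_v=\alpha_v/\beta_v$, with $\alpha_v,\beta_v$ holomorphic on the closed disc and $\beta_v(0)=1$. Let $M_v\ge1$ bound both functions, and put $M=\prod_{v\in S}M_v$. These data do not depend on $Y$.

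Let $d$ be the degree of $Y\to\pp^1$. Choose a basis $g_1,\dots,g_d$ of $\qq(Y)|\qq(t)$ which is integral over $\zz[t]$, and expand it at $y$ in $\qq[[t]]$. For $p\notin S$ the series $g_i$ converge on the unit disc and are bounded by $1$ there, so they lie in $\zz_p[[t]]$. For $v\in S$ choose a polynomial $\gamma_v$ with $\gamma_v(0)=1$ which cancels the poles of the pullbacks of all $g_i$ to the closed disc.

For $D\ge1$, consider the $2^{dD^2}$ distinct series
$$\sum_{i=1}^d\sum_{k=0}^{D-1}c_{ik}t^kg_i,\qquad c_{ik}\in\zz,\quad 0\le c_{ik}<2^D.$$
Let $f=et^n+O(t^{n+1})$ be the difference of two of them. Then $|e|_p\le1$ for $p\notin S$. For $v\in S$, the product of $\gamma_v\beta_v^D$ with the pullback of $f$ is holomorphic on the closed disc, and its coefficient of $s^n$ is $e\varphi_v'(0)^n$. By Cauchy's inequality,
$$|e|_p\le C_pM_p^D|\varphi_p'(0)|_p^{-n}\quad(p\in S),\qquad |e|_\infty\le C_\infty D2^DM_\infty^D|\varphi_\infty'(0)|^{-n},$$
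with constants $C_v$ independent of $D$ and $n$. At most $1+BR^{-n}$ rational numbers satisfy all these inequalities, where $B=2D(2M)^D\prod_{v\in S} C_v$.

Thus, once the first $n$ coefficients of one of our series are given, the next one has at most $1+BR^{-n}$ possible values. Hence
$$dD^2\log2\le\sum_{n\ge0}\log(1+BR^{-n})=\frac{(\log B)^2}{2\log R}+O(\log B).$$
Letting $D\to\infty$ gives $d\le(\log 2M)^2/(2\log2\cdot\log R)$.
\end{proof}

\subsection{Covers of $p$-adic discs}
Put $\rho_p:=p^{-p/(p-1)}$. The next lemma is a variant of a theorem of Dwork and Robba \cite{DR}. We use Dwork's transfer theorem (\cite[Sections 9.6 and 9.7]{Ked}): if a finite differential module over $\cc_p\langle s\rangle$ has a full set of solutions on the disc of radius $\rho\le1$ around a generic point of absolute value $1$, then it has a full set of solutions on $|s|<\rho$.

\begin{lemma}\label{disc}
Let $W$ be an \'etale torsor under a finite group over the unit disc of $\cc_p$. Consider its wild inertia groups at the Gauss points of radius $r\in p^\qq$, $r<1$. If they are all elementary abelian, then $W$ splits over $|s|<\rho_p$. If they are all trivial, then $W$ splits over the whole disc.
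\end{lemma}
\begin{proof}
Restrict to the closed disc of radius $r$ and rescale it to radius $1$; at the end we let $r\to1$. Then $W$ is given by a finite \'etale $\cc_p\langle s\rangle$-algebra $B$, which is a differential module.

Let $L$ be the completion of $\cc_p(s)$ for the Gauss norm. Let $t$ be a generic point in a complete algebraically closed field $\Omega$. Taylor expansion at $t$ maps the valuation ring $O_L$ to $O_\Omega[[s-t]]$. The value group of $L$ is divisible, so every finite tame extension $L'|L$ is unramified, and Hensel's lemma extends this map to $O_{L'}$. An elementary abelian $p$-extension of $L'$ is generated by $p$-th roots of units $f$. Such a unit satisfies $|f(s)/f(t)-1|\le|s-t|$, so it has an analytic $p$-th root on $|s-t|<\rho_p$.

Therefore $B$ splits on the generic disc of radius $\rho_p$, resp.\ $1$. By the transfer theorem, $B$ has a basis of horizontal sections on the disc of the same radius around $0$. The horizontal sections form a finite reduced $\cc_p$-algebra, whose idempotents split $W$.
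\end{proof}

\begin{defi}[Hurwitz curve]
Let $C$ be a smooth connected projective curve over an algebraically closed field of characteristic $0$. For $x\in C$, let $\mathcal F(C,x)$ be the set of isomorphism classes of connected Galois covers of $C$ with group isomorphic to $A_5$, branched exactly at $x$, with ramification index $2$. These sets are the fibres of a finite \'etale cover $\hur_C\to C$ (cf.\ \cite[Exp.\ XIII]{SGA}), the \textit{Hurwitz curve} of $C$.
\end{defi}

Put
$$\sigma_2:=2^{-6},\qquad\sigma_3:=3^{-3},\qquad\sigma_5:=5^{-5/2},\qquad\sigma_p:=1\quad(p\ge7).$$

\begin{lemma}\label{move}
Let $C$ be as above, over $\cc_p$, and let $\{|z|<1\}$ be a disc embedded as an open subset of $C$. Then $\hur_C\to C$ splits over $|z|<\sigma_p$.
\end{lemma}
\begin{proof}
Let $\rho=\rho_p$ for $p\le5$ and $\rho=1$ otherwise, so that $\sigma_p=|4|_p\rho^2$. Take $W\in\mathcal F(C,0)$. Its normalized pullback along $z=w^2$ is an \'etale $A_5$-torsor over $|w|<1$. The Sylow subgroups of $A_5$ are elementary abelian, so by Lemma \ref{disc} this torsor splits over $|w|<\rho$. Thus, over $|z|<\rho^2$, the cover $W$ is induced from the double cover $w^2=z$.

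Choose $r<\rho^2$ and $r'<|4|_pr$ in $p^\qq$, and let $U$ be the closed disc $|u|\le r'$. For $u\in U$ and $r\le|z|<\rho^2$, the binomial series for $(1-u/z)^{1/2}$ converges. It identifies the covers $w^2=z$ and $w^2=z-u$ there. We can therefore glue the constant family $W\times U$, taken outside $|z|<r$, to the $A_5$-cover induced from $w^2=z-u$, taken over $|z|<\rho^2$.

The result is a finite cover of $C\times U$, algebraic by rigid GAGA. Its fibre at $u$ belongs to $\mathcal F(C,u)$, and its fibre at $0$ is $W$. This gives a section of $\hur_C$ over $U$ through $W$. Since $W$ was arbitrary and $r'$ can approach $\sigma_p$, the lemma follows.
\end{proof}

\subsection{The covers $H_V$}
Fix a prime $\ell\ge7$. Let $k\ge4$ and $N=\ell^k$. Let $X=X(N)$ be the compactified moduli curve of elliptic curves $E$ with a symplectic isomorphism $\zz/N\times\mu_N\cong E[N]$. It is defined over $\qq$, is geometrically connected, and has good reduction away from $\ell$. The extension $\qbar(X)|\qq(j)$ is Galois. Its group $\mathcal G$ acts on the normal subgroup $Gal(\qbar(X)|\qbar(j))=PSL_2(\zz/N)$ through conjugation by $GL_2(\zz/N)$.

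Put $M=H^1(X_{\qbar},\ff_2)$, equipped with the intersection pairing.

\begin{lemma}\label{spaces}
There is a set $\mathcal V_k$ of $2^{k-3}$ distinct $\mathcal G$-stable subspaces of $M$, all of the same dimension, such that $V^\perp\not\subseteq V'$ for all $V,V'\in\mathcal V_k$.
\end{lemma}
\begin{proof}
For $i\ge1$, let $K_i\le SL_2(\zz/N)$ be the kernel of reduction modulo $\ell^i$. It has odd order, so $M^{K_i}=H^1(X(\ell^i)_{\qbar},\ff_2)$. For $4\le i\le k$, the quotient $K_{i-2}/K_i$ is the additive group $\mathfrak{sl}_2(\zz/\ell^2)$. Fix a faithful character $\psi:\zz/\ell^2\to\overline{\ff}_2^\times$. The characters of this quotient are then $\eta\mapsto\psi(\operatorname{tr}\xi\eta)$, with $\xi\in\mathfrak{sl}_2(\zz/\ell^2)$.

Let $\Xi^+$, resp.\ $\Xi^-$, be the set of all $\xi$ with $\det\xi=\ell u$, where $u$ is a non-zero square, resp.\ a non-square, modulo $\ell$. Such a $\xi$ reduces to a non-zero nilpotent matrix modulo $\ell$, and the determinant is smooth at these matrices. Hence $|\Xi^+|=|\Xi^-|>0$. Both sets are invariant under $GL_2$-conjugation and under multiplication by units. The sums of the corresponding eigenspaces therefore descend to $\mathcal G$-stable subspaces $M_i^\pm\subseteq M^{K_i}$.

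The cover $X(\ell^i)\to X(\ell^{i-2})$ is branched only at the cusps, with inertia groups generated by conjugates of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. If the character of $\xi$ is trivial on one of these groups, then $\xi$ is conjugate to a triangular matrix, so $-\det\xi$ is a square in $\zz/\ell^2$. This is not the case for $\xi\in\Xi^\pm$. The rank one local system of such a $\xi$ is thus ramified at every cusp. Its multiplicity in $M^{K_i}$ is consequently minus the Euler characteristic of the open curve $Y(\ell^{i-2})$. It follows that $\dim M_i^+=\dim M_i^->0$.

The spaces $M_i^\pm$ contain no non-zero $K_{i-1}$-fixed vectors. Hence their sum is direct, meets $M^{K_3}\ne0$ trivially, and is orthogonal to $M^{K_3}$. The spaces $\bigoplus_{i=4}^kM_i^{\epsilon_i}$ with $\epsilon_i\in\{+,-\}$ have the required properties.
\end{proof}

For $V\in\mathcal V_k$, let $C_V\to X_{\qbar}$ be the connected \'etale cover with group $\operatorname{Hom}(V,\ff_2)$ defined by $V$. Since $V$ is $\mathcal G$-stable, $\qbar(C_V)|\qq(j)$ is Galois. Its group $\mathcal G_V$ acts semilinearly on $C_V$, and hence, by transport of structure, on $\hur_V:=\hur_{C_V}$. Galois descent gives a normal curve
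$$H_V:=\hur_V/\mathcal G_V\longrightarrow\pp^1_\qq$$
over $\qq$, whose normalized pullback to $C_V$ is $\hur_V$.

The cover $H_V$ is unramified outside $j\in\{0,1728,\infty\}$. Its fibre at any other point is identified with $\mathcal F(C_V,x)$, for any $x\in C_V$ above that point. The genus of $C_V$ depends only on $k$. So does the degree $m_k$ of $H_V$, and $m_k\to\infty$ as $k\to\infty$.

\subsection{The monodromy groups}
The passage from connectedness to alternating monodromy in the next proof follows Dunfield and Thurston \cite[Theorem 7.4]{DT}; it is also used in \cite{RV}.

\begin{lemma}\label{full}
If the complex curve $C$ has sufficiently large genus, then the monodromy group of $\hur_C\to C$ contains the alternating group of the fibre.
\end{lemma}
\begin{proof}
We use the following case of a theorem of Catanese, L\"onne and Perroni (\cite[Theorem 3.4]{CLP}). Let $\mathcal C$ be a non-trivial conjugacy class of a finite group $G$. Assume that $H_2(G,\zz)$ is generated by the classes of the tori given by commuting pairs $(g,h)$ with $g\in\mathcal C$; their group $H_{2,\mathcal C}(G)$ then vanishes. If the genus of $C$ is large, then any two epimorphisms $\pi_1(C\setminus\{x\})\to G$ sending the loop around $x$ into $\mathcal C$ differ by an automorphism of $G$ and a mapping class of $(C,x)$.

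Take $G=A_5^6$, and let $\mathcal C$ consist of the $6$-tuples of involutions. The group $H_2(A_5,\zz)=\zz/2$ is generated by the torus of a Klein four-subgroup. Applying this in each coordinate verifies the hypothesis. Any six distinct elements of $\mathcal F(C,x)$ combine to an epimorphism onto $G$ of the above type. So the mapping class group is transitive on the $6$-element subsets of $\mathcal F(C,x)$. A $6$-homogeneous group of degree at least $12$ is $6$-transitive (\cite{LW}), and by the classification a $6$-transitive group is alternating or symmetric.

The monodromy group of $\hur_C\to C$ is the image of the point-pushing subgroup $\pi_1(C,x)$, which is normal in the mapping class group. It remains to see that this image is non-trivial. Take a simple loop $\alpha$ through $x$, a simple closed curve $\beta$ crossing $\alpha$ once, and a cover in $\mathcal F(C,x)$ with trivial monodromy along $\beta$. Pushing $x$ around $\alpha$ turns the monodromy along $\beta$ into an involution.
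\end{proof}

\begin{lemma}\label{indep}
Let $k$ be large, $m=m_k$, and $V\ne V'$ in $\mathcal V_k$. Then the geometric monodromy group of $H_V\sqcup H_{V'}$ contains $A_m\times A_m$.
\end{lemma}
\begin{proof}
Choose a general point $x\in X(\cc)$, with lifts $x_V\in C_V$ and $x_{V'}\in C_{V'}$. Put $\mathcal F=\mathcal F(C_V,x_V)$ and $\mathcal F'=\mathcal F(C_{V'},x_{V'})$. Let $\Lambda$ be the group of mapping classes of $(X,x)$ acting trivially on $M$. Its elements lift uniquely to $(C_V,x_V)$ and to $(C_{V'},x_{V'})$, so $\Lambda$ acts on $\mathcal F$ and $\mathcal F'$. The normal subgroup $\Pi=\pi_1(X,x)$ acts by the monodromy of the pullbacks of $H_V$ and $H_{V'}$ to $X$. By Lemma \ref{full}, it induces at least $A_m$ on each set.

By Goursat's lemma, and since $m>6$, it suffices to exclude a $\Pi$-equivariant bijection $\mathcal F\to\mathcal F'$. Such a bijection would be unique, because $A_m$ has trivial centralizer in $S_m$. As $\Pi$ is normal, it would be $\Lambda$-equivariant. We exhibit an element of $\Lambda$ which is trivial on $\mathcal F$ but not on $\mathcal F'$.

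A vector space is not the union of two proper subspaces. So by Lemma \ref{spaces} there is a class in $V^\perp$ lying in neither $V'^\perp$ nor $V'$. Represent its Poincar\'e dual by a simple closed curve $\gamma$ avoiding $x$. Let $\tau\in\Lambda$ be the $30$-th power of the Dehn twist along $\gamma$.

The components of the preimage of $\gamma$ in $C_V$ have degree $1$ over $\gamma$. Thus $\tau$ lifts to a product of $30$-th powers of Dehn twists. Since $A_5$ has exponent $30$, this lift acts trivially on $\mathcal F$.

The components $\gamma_1,\dots,\gamma_s$ of the preimage in $C_{V'}$ have degree $2$. Thus $\tau$ lifts to the product of the $15$-th powers of the twists along the $\gamma_i$. The class of $\gamma$ is not in $V'$, so $\pi_1(X\setminus\gamma)$ surjects onto $\operatorname{Hom}(V',\ff_2)$, and the complement of the $\gamma_i$ is connected. Hence some simple closed curve $\delta$ crosses $\gamma_1$ once and misses the other $\gamma_i$. Choose a cover in $\mathcal F'$ with trivial monodromy along $\delta$ and monodromy of order $2$ along $\gamma_1$; the remaining handles allow us to arrange surjectivity and the required branching. After applying $\tau$, the monodromy along $\delta$ has order $2$. So $\tau$ is non-trivial on $\mathcal F'$.
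\end{proof}

\subsection{The decomposition groups}
Let $a,b,c,\ell$ be as in Theorem \ref{crit}. Consider the elliptic curve
$$E_\lambda:\ y^2=x\bigl(x^2+(4-2\lambda)x+\lambda^2\bigr).$$
It has discriminant $2^8\lambda^4(1-\lambda)$ and $j$-invariant
$$J(\lambda)=\frac{16(\lambda^2-16\lambda+16)^3}{\lambda^4(1-\lambda)}.$$
Set $\lambda_0=a/c$, $j_0=J(\lambda_0)$ and $d_p=\min(|\lambda_0|_p,|1-\lambda_0|_p)$. Let
$$\Sigma=\{p\ge7:\ p\mid abc,\ \ell\nmid v_p(abc)\}.$$
Then $\ell\in\Sigma$. From the formula for $J$ and its logarithmic derivative one reads off
\begin{equation}\label{val}
|j_0|_p=|a^4bc|_p^{-1},\qquad|J'(\lambda_0)|_p=|j_0|_p/d_p\qquad(p\in\Sigma).
\end{equation}
In particular $j_0\notin\{0,1728\}$ and $J'(\lambda_0)\ne0$.

We first find discs, independent of $k$ and $V$, along which the covers split. Put $\theta_2=2^{-10}$, and $\theta_p=\sigma_p$ for odd $p$.

\begin{lemma}\label{radii}
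Let $p\ne\ell$. The restriction of $J$ to the disc $|\lambda-\lambda_0|_p<\theta_pd_p$ lifts to $H_V$ through every point above $j_0$.
\end{lemma}
\begin{proof}
Over $|\lambda-\lambda_0|_p<d_p$, the level structures on $E_\lambda$ modulo $\pm1$ form an \'etale $PSL_2(\zz/N)$-torsor. Consider its wild inertia at a Gauss point. If $E_\lambda$ has potentially multiplicative reduction there, wild inertia acts on $E_\lambda[N]$ through $\pm1$. Otherwise it acts through a $p$-group of automorphisms of the reduced curve. For odd $p$ this group is trivial, since an automorphism of order $3$ cannot fix the point $(0,0)$ of order $2$. For $p=2$ it lies in $Q_8$, and is elementary abelian modulo $\pm1$.

Put $\epsilon=\rho_2=1/4$ for $p=2$, and $\epsilon=1$ otherwise. By Lemma \ref{disc}, $J$ lifts to a map $\psi$ from $|\lambda-\lambda_0|_p<\epsilon d_p$ to $X$. The curve $X$ has good reduction of positive genus, so by L\"uroth's theorem $\psi$ lands in a single residue disc $\{|z|<1\}$. Centre $z$ at $\psi(\lambda_0)$. The Schwarz lemma gives
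$$|z(\psi(\lambda))|\le|\lambda-\lambda_0|_p/(\epsilon d_p).$$
By Lemma \ref{disc}, $C_V\to X$ splits over $|z|<\epsilon$. By Lemma \ref{move}, $\hur_V\to X$ then splits over $|z|<\epsilon\sigma_p$. Since $\epsilon^2\sigma_p=\theta_p$, the assertion follows.
\end{proof}

At the primes in $\Sigma$ we will use much larger discs, on which the covers do not split. This requires control of fields of definition.

\begin{lemma}\label{rational}
Let $p\ge7$, let $K$ be an algebraic extension of $\qq_p^{ur}$, and let $x\in X(K)$. If $p=\ell$, assume that the absolute Galois group $G_K$ is a pro-$\ell$ group and that $X$ has semistable reduction over a finite extension of $\qq_\ell$ contained in $K$. Then $C_V\to X$ has a $K$-model such that all points above $x$ of the corresponding model of $\hur_V$ are $K$-rational.
\end{lemma}
\begin{proof}
Let $\Pi'$ be the maximal prime-to-$p$ quotient of the geometric fundamental group of $X\setminus\{x\}$. The outer action of inertia on $\Pi'$ is trivial in the case of good reduction (\cite[Exp.\ XIII]{SGA}). The outer action of wild inertia is trivial in the case of semistable reduction, by logarithmic specialization (see \cite{Kis}). So $G_K$ has trivial outer action in either case. Since $\Pi'$ has trivial centre, the corresponding arithmetic fundamental group is $\Pi'\times G_K$. All covers classified by $\Pi'$, and all maps between them, therefore descend compatibly to $K$.

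Let $x'\in C_V$ lie above $x$, and let $W\in\mathcal F(C_V,x')$. The Galois closure of $W\to X$ is \'etale outside $x$, and its degree has no prime factor larger than $5$. So $W\to C_V\to X$ descends to $K$. In particular the unique branch point $x'$ of $W\to C_V$ is rational, and $W$ is a $K$-point of $\hur_V$.
\end{proof}

A $K$-model of $C_V\to X$ amounts to an action of $G_K$ through $\mathcal G_V$. Hence the map $\hur_V\to H_V$ is defined over $K$ for every such model.

\begin{cor}\label{unram}
The fibre of $H_V$ at $j_0$ is unramified outside $P$.
\end{cor}
\begin{proof}
For $p\notin P$, the curve $E_{\lambda_0}$ has good reduction and $p\ne\ell$. So $X$ has a point over $\qq_p^{ur}$ above $j_0$, and Lemma \ref{rational} applies.
\end{proof}

For $p\in\Sigma$, let $q_0\in\qq_p$ be the Tate parameter belonging to $j_0$. By (\ref{val}), its valuation is prime to $\ell$.

\begin{lemma}\label{kummer}
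For $p\in\Sigma$, there is a field $K$ satisfying the hypotheses of Lemma \ref{rational} which contains $\mu_N$ but no $\ell$-th root of $q_0$.
\end{lemma}
\begin{proof}
For $p\ne\ell$, take $K=\qq_p^{ur}$. Now let $p=\ell$. Let $I_w$ be the wild inertia group of $\qq_\ell$. Let $I_0\le I_w$ be the subgroup acting trivially on $\mu_N$ and on $H^1(X_1(N^2)_{\qbar},\qbar_2)$, and let $K$ be its fixed field. The curve $X$ is covered by $X_1(N^2)$ over $\qq$, via $(E,Q)\mapsto E/\langle NQ\rangle$. So the $4$-torsion of the Jacobian of $X$ is $K$-rational. By the criteria of Raynaud and Deligne--Mumford, $X$ has the required semistable reduction.

By Eichler--Shimura theory, $H^1(X_1(N^2)_{\qbar},\qbar_2)$ is a direct sum of two-dimensional Galois representations. On each of them $I_w$ acts through a finite $\ell$-group, and hence through two characters, which $G_{\qq_\ell}$ permutes. Therefore $g^2$ centralizes $I_w/I_0$ for every $g\in G_{\qq_\ell}$.

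The Kummer character $\eta:I_w\to\mu_\ell$ of $q_0$ is non-trivial, since $\ell\nmid v_\ell(q_0)$. It satisfies $\eta(g\sigma g^{-1})=\eta(\sigma)^{\chi(g)}$, where $\chi$ is the cyclotomic character. As $\ell>3$, there is $g$ with $\chi(g)^2\not\equiv1$ mod $\ell$. Thus $\eta$ does not factor through $I_w/I_0$.
\end{proof}

\subsection{Specialization}
\begin{prop}\label{index}
Under the hypotheses of Theorem \ref{crit}, there is a constant $d_0$ with the following property. Let $k\ge4$, and let $H$ be a disjoint union of covers $H_V$ with $V\in\mathcal V_k$. Then the Galois group of the fibre of $H$ at $j_0$ has index at most $d_0$ in the Galois group of $H$ over $\qq(j)$.
\end{prop}
\begin{proof}
Let $\widetilde H\to\pp^1_\qq$ be the Galois closure of $H$, with group $A$. Let $z\in\widetilde H(\qbar)$ be a point above $j_0$, and let $\Gamma\le A$ be its decomposition group. The curve $Y=\widetilde H/\Gamma$ has degree $[A:\Gamma]$ over $\pp^1$, and the image $y$ of $z$ is rational and unramified. We construct maps $\varphi_v$ as in Lemma \ref{box}, independent of $H$, which lift to $Y$ through $y$. Write $R_v=|\varphi_v'(0)/J'(\lambda_0)|_v$, so that $R=\prod_vR_v$ by the product formula.

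Note that $\widetilde H$ is a component of a normalized fibre power of $H$. So a non-constant map from a disc lifts to $\widetilde H$ through $z$ as soon as it lifts to $H$ through every point above $j_0$.

\textbf{Case 1:} $v=\infty$. Let $I$ be the component of $\rr\setminus\{0,1\}$ containing $\lambda_0$. The domain $(\cc\setminus\rr)\cup I$ is simply connected and $E_\lambda$ is smooth over it. So $J$ lifts from this domain to $X$, and then to the \'etale covers $\hur_V$ of $X$. Let $\varphi_\infty$ be the composite of $J$ with a Riemann map centred at $\lambda_0$. The conformal radius is $4|\lambda_0|$, $4\lambda_0(1-\lambda_0)$ or $4(\lambda_0-1)$, according as $\lambda_0<0$, $0<\lambda_0<1$ or $\lambda_0>1$. With $h=\max(|a|,|b|,|c|)$, this gives in each case
$$R_\infty=\frac{4|ab|}{|c|h}.$$

\textbf{Case 2:} $v=p\notin\Sigma$. Parametrize the disc of Lemma \ref{radii} linearly and compose with $J$. This gives $R_p=\theta_pd_p$. For almost all $p$ we have $\theta_pd_p=1$, and $J$ maps the residue disc of $\lambda_0$ isomorphically onto that of $j_0$. For these $p$ we may take $\varphi_p(s)=j_0+s$.

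\textbf{Case 3:} $v=p\in\Sigma$. Put $\varphi_p(s)=(j_0^{-1}+s)^{-1}$. By (\ref{val}), $R_p=d_p|j_0|_p$. The map $\varphi_p$ parametrizes the whole disc $|1/j|_p<1$, on which the Tate parameter $q$ is also a coordinate. We must find a section of $Y$ through $y$ over this disc.

The Tate curve with parameter $q=w^N$ carries the level structure given by $w$ and $\mu_N$. This embeds the disc $|w|<1$ into $X$ over $\qq_p$, with $w=0$ a rational cusp. Since $p\ge7$, Lemmas \ref{disc} and \ref{move} show that every $\hur_V\to X$ splits over this disc. Let $K$ be as in Lemma \ref{kummer}. Each section is determined by its value at the cusp, so by Lemma \ref{rational} all sections are defined over $K$.

Choose $w_0$ with $w_0^N=q_0$. The sections yield an analytic map $f:\{|w|<1\}\to\widetilde H$, defined over $K$, lying over $w\mapsto q=w^N$, with $f(w_0)=z$. By Lemma \ref{kummer}, there is $\sigma\in G_K$ with $\sigma(w_0)=\zeta w_0$ for a primitive $N$-th root of unity $\zeta$. By the definition of $\Gamma$, we have $\sigma(z)=\gamma z$ for some $\gamma\in\Gamma$. Hence
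$$f(\zeta w_0)=\sigma(f(w_0))=\gamma f(w_0).$$
The lifts $f(\zeta w)$ and $\gamma f(w)$ agree at a point where $\widetilde H\to\pp^1$ is unramified, so they coincide. The composite of $f$ with $\widetilde H\to Y$ is thus $\mu_N$-invariant. It descends to the required section over $|q|<1$.

Finally, $\prod_pd_p=|c|/|ab|$, and $\prod_{p\in\Sigma}|j_0|_p\ge a_0^4$ by (\ref{val}). Therefore
$$R\ge\frac4h\cdot2^{-10}\cdot3^{-3}\cdot5^{-5/2}\cdot a_0^4=\frac{a_0^4}{\kappa h}>1,$$
and Lemma \ref{box} bounds $[A:\Gamma]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $k$ be so large that Lemma \ref{indep} applies and $m=m_k>d_0$. Let $V\ne V'$ be in $\mathcal V_k$. The group $A_m$ has no proper subgroup of index less than $m$. So by Proposition \ref{index}, the Galois group of the fibre of $H_V\sqcup H_{V'}$ at $j_0$ contains $A_m\times A_m$. The fibres of $H_V$ and $H_{V'}$ are therefore non-isomorphic full fields of degree $m$. By Corollary \ref{unram}, they are unramified outside $P$. Hence $F_P(m_k)\ge2^{k-3}$ for all large $k$.
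\end{proof}

\section{Explicit sets of primes}\label{explicit}
We now prove Theorem \ref{main}. Since $F_P(m)$ is monotone in $P$, it suffices to find, for each $T$, a triple as in Theorem \ref{crit} whose prime divisors lie in $\pi(T)$.

\subsection{The sets $\{2,3,5,\ell\}$}
Let $\ell\ge7$ and $\ell\nmid e$. Suppose that $a=\ell^e\ge73$ is the sum of two positive integers $c$ and $-b$ with no prime factor larger than $5$. Then $a_0=a=\max(|a|,|b|,|c|)$ and $a^3>\kappa$, so Theorem \ref{crit} applies. We have
\begin{align*}
7^4&=2400+1,&11^2&=120+1,&13^2&=144+25,&17^2&=288+1,\\
31^2&=960+1,&41^2&=1600+81,&73&=72+1,&127&=125+2.
\end{align*}
This gives:

\begin{cor}\label{four}
Let $\mathcal L=\{7,11,13,17,31,41,73,127\}$. For every $\ell\in\mathcal L$, the sequence $F_{\{2,3,5,\ell\}}(m)$ is unbounded.
\end{cor}

For example, the fields obtained for $\{2,3,5,7\}$ are all fibres at the single point
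$$j_0=J\!\left(\frac{2401}{2400}\right).$$

\subsection{The alternating and sporadic groups}
The order of $A_n$ is divisible by $7$ for $n\ge7$. So is the order of every sporadic group other than $M_{11}$, $M_{12}$ and $J_3$, whose orders are divisible by $11$, $11$ and $17$ respectively. The order of the Tits group is divisible by $13$. Corollary \ref{four} thus proves Theorem \ref{main} for all these groups.

\subsection{The groups of Lie type}
Let $T$ be a group of Lie type satisfying the hypothesis of Theorem \ref{main}, with parameter $q=r^f$ and $r$ prime. Since $3$ divides $|T|$, it is not a Suzuki group. So $\pi(T)$ contains all primes dividing $q(q^2-1)$. By Corollary \ref{four}, we may assume that $\pi(T)\cap\mathcal L=\emptyset$.

For $f\ge4$, Zsigmondy's theorem provides a primitive prime divisor $\ell_0$ of $r^{2f}-1$. It satisfies $\ell_0\equiv1$ mod $2f$, so $\ell_0>2f\ge8$.

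\textbf{Case 1:} $r\ge7$. Then $r\ge11$. Take $(a,b,c)=(q^2,-1,q^2-1)$. If $r\nmid f$, put $\ell=r$. If $r\mid f$, put $\ell=\ell_0$; then $\ell>2f>r$, and so $0<v_\ell(c)<2f<\ell$. In both cases $\ell\nmid v_\ell(abc)$ and $a_0=a\ge73$. Theorem \ref{crit} applies.

\textbf{Case 2:} $r=2$ and $f\ge8$, or $r=3$ and $f\ge6$, or $r=5$ and $f\ge4$. For $\epsilon=\pm1$, take
$$(a,b,c)=\bigl((q+\epsilon)^2,\,-4\epsilon q,\,(q-\epsilon)^2\bigr),$$
divided by $4$ if $q$ is odd, and put $\ell=\ell_0$. For every prime $p\ge7$ we have $v_p(abc)<2f<\ell$. Hence $\ell\nmid v_\ell(abc)$, and $a_0$ is the square of the prime-to-$30$ part of $q+\epsilon$.

By lifting the exponent, the $\{2,3,5\}$-part of $q^2-1$ is at most $uf$, where $u=15,40,24$ for $r=2,3,5$ respectively. So $a_0\ge(q^2-1)/(uf)$ for one choice of $\epsilon$. The inequality of Theorem \ref{crit} then follows from
$$q-1>\kappa^{1/6}(uf)^{2/3}.$$
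For $q=256$, $729$ and $625$, the right-hand side is less than $210$, $335$ and $180$ respectively. The inequality persists as $f$ grows.

\textbf{Case 3:} The remaining values of $q$. For $q\in\{8,16,32,64,128,27,81,243,25,125\}$, the number $q^2-1$ has a prime divisor in $\mathcal L$. This leaves $q\in\{2,3,4,5,9\}$. Since $7\mid q^6-1$, the order formulas show that $7$ divides $|T|$ unless $T$ is $PSL_n(q)$ or $PSU_n(q)$ with $n\le5$, or $PSp_4(q)$. The groups $PSL_2(q)$ have no prime divisor larger than $5$. For the other groups, $|T|$ is divisible by all primes larger than $5$ that divide the corresponding entry below.
\begin{center}
\begin{tabular}{l|l|ccccc}
$T$&factor&$q=2$&$3$&$4$&$5$&$9$\\\hline
$PSL_n(q)$, $3\le n\le5$&$q^2+q+1$&$7$&$13$&$21$&$31$&$91$\\
$PSU_n(q)$, $3\le n\le5$&$q^2-q+1$&$3$&$7$&$13$&$21$&$73$\\
$PSp_4(q)$&$q^2+1$&$5$&$10$&$17$&$26$&$82$
\end{tabular}
\end{center}
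All entries except $3$, $5$ and $10$ have a prime divisor in $\mathcal L$. These three entries correspond to $PSU_5(2)$, whose order is divisible by $11$, and to $PSU_4(2)\cong PSp_4(3)$ and $PSp_4(2)'\cong A_6$, which have no prime divisor larger than $5$. This completes the proof of Theorem \ref{main}.

\medskip
\noindent\textbf{Remark:} The proof needs a prime $\ell\in P$ not dividing $|A_5|$. Only at such primes do Lemmas \ref{move} and \ref{rational} control the covers on an entire disc around a cusp. For this reason the argument does not reach the set $\{2,3,5\}$.

\end{document}
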